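\documentclass{amsart}
\usepackage{amssymb}
\usepackage[left=3cm,right=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\qf}{\mathfrak{q}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Dm}{D_{n}^{(m)}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dinv}{dinv}
\DeclareMathOperator{\arm}{arm}
\DeclareMathOperator{\leg}{leg}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Cat}{Cat}

\title{The Strip Decomposition and the Powers of the Diagonal Ideal}
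\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $I$ be the ideal generated by the alternating polynomials in two sets of $n$ variables. By a theorem of Haiman, the minimal number of generators of $I^{m}$ is the number of $m$-Dyck paths of height $n$. The strip decomposition cuts such a path into $m$ ordinary Dyck paths. We attach a determinant to every strip, and we prove that the products of these determinants generate $I^{m}$ minimally, for all $m$ and $n$. This settles a conjecture of Lee, Li and Loehr. For the proof we show that the special fiber ring of $I$ is an associated graded ring of the toric ring of Dyck paths, in which the products of determinants lift to a triangular basis. As a consequence we obtain a new proof of the combinatorial formula for the higher $q,t$-Catalan numbers.
\end{abstract}

\maketitle

\section{Introduction and Results}
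  \label{sec:introduction}
Several families of lattice paths count the dimensions of vector spaces for which no basis indexed by these paths is known. A prominent example comes from the theory of diagonal harmonics. Let the symmetric group $\mathfrak{S}_{n}$ act on $R=\CC[x_{1},\ldots,x_{n},y_{1},\ldots,y_{n}]$ by permuting the pairs $(x_{i},y_{i})$. The \emph{diagonal ideal} $I$ is the ideal generated by the alternating polynomials. If $\mf$ denotes the ideal generated by all the variables, then
\[
	M_{m}=I^{m}/\mf I^{m}
\]
is the space of minimal generators of $I^{m}$. It is bigraded, and its Hilbert series is the \emph{higher $q,t$-Catalan number}. Haiman proved that the dimension of $M_{m}$ is the cardinality of the set $\Dm$ of $m$-Dyck paths of height $n$~\cite{haiman02}. His proof is geometric, and it does not name any generators. He asked for an explicit rule in the case $m=1$~\cite{haiman04}, and Lee, Li and Loehr conjectured such a rule for every $m$~\cite{lee13}.

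This rule is best stated in terms of the \emph{strip decomposition}, which Kallipoliti and M\"uhle used to relate the $m$-Tamari lattice to the $m$-cover poset of the Tamari lattice~\cite{kallipoliti15}. The $j$-th strip of $\pf\in\Dm$ consists of the east-steps number $j,j+m,\ldots,j+(n-1)m$. For the $k$-th east-step, let $a_{k}$ be the number of full squares between this step and the line $x=my$. Let $b_{k}$ be the number of times that $\pf$ returns to the parallel of this line through the endpoint of the step. We form one $n\times n$ determinant for each strip, and multiply:
\begin{equation}\label{eq:strip_determinant}
	\Delta_{\pf}=\prod_{j=1}^{m}\det\Bigl(x_{i}^{b_{k}}y_{i}^{a_{k}}\Bigr)_{1\leq i\leq n,\;k\in\{j,j+m,\ldots,j+(n-1)m\}}.
\end{equation}
Our main result confirms the conjecture of Lee, Li and Loehr.

\begin{theorem}\label{thm:basis}
	For all $m,n>0$, the classes of the polynomials $\Delta_{\pf}$, for $\pf\in\Dm$, form a basis of $M_{m}$. Equivalently, these polynomials form a minimal generating set of $I^{m}$.
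\end{theorem}

The polynomial $\Delta_{\pf}$ has degree $\dinv(\pf)=\sum_{k}b_{k}$ in $x$ and degree $\area(\pf)=\sum_{k}a_{k}$ in $y$. Hence we recover the following formula, which is due to Garsia and Haglund for $m=1$~\cite{garsia02} and to Mellit in general~\cite{mellit21}. Neither of these results is used in our proof.

\begin{corollary}\label{cor:hilbert}
	The bigraded Hilbert series of $M_{m}$ is $\sum_{\pf\in\Dm}q^{\dinv(\pf)}t^{\area(\pf)}$.
\end{corollary}

\smallskip

In the first part of this article we work with a combinatorial model of $M_{m}$. We encode a path $\pf$ whose east-steps have heights $h_{1},h_{2},\ldots,h_{mn}$ by the monomial $v^{\pf}=v_{h_{1}}v_{h_{2}}\cdots v_{h_{mn}}$, and we write $V_{m}$ for the span of these monomials in $\CC[v_{1},\ldots,v_{n}]$. The strip decomposition then becomes a distinguished factorization of $v^{\pf}$ into $m$ monomials from $V_{1}$. We deform each determinant in \eqref{eq:strip_determinant} to a determinant of Jacobi--Trudi type, and we denote the product of these by $P_{\pf}$, see Definition~\ref{def:deformed}.

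\begin{theorem}\label{thm:triangular}
	There is a total order $\prec$ on $\Dm$ such that for every $\pf\in\Dm$ we have
	\[
		P_{\pf}=c_{\pf}v^{\pf}+\sum_{\qf\prec\pf}c_{\pf,\qf}v^{\qf},\qquad\text{with}\;c_{\pf}\neq 0.
	\]
	In particular, the polynomials $P_{\pf}$ form a basis of $V_{m}$.
\end{theorem}

In the second part we connect this model with the diagonal ideal. The link is a pair of matrices which satisfies $XY-YX=-Y$ instead of $XY-YX=0$. We put $V_{0}=\CC$.

\begin{theorem}\label{thm:degeneration}
	The toric ring $\bigoplus_{m\geq 0}V_{m}$ has a multiplicative filtration whose associated graded ring is isomorphic to the special fiber ring $\bigoplus_{m\geq 0}I^{m}/\mf I^{m}$.
\end{theorem}

Theorem~\ref{thm:basis} then follows from a comparison of degrees, which shows that the basis of Theorem~\ref{thm:triangular} is compatible with this filtration.

\smallskip

Let us compare these results with earlier work. For $m=1$ the rule \eqref{eq:strip_determinant} goes back to a conjecture of Can and Loehr, see \cite{lee11}. The articles \cite{lee11,lee13} contain partial results for bidegrees close to the largest total degree. Carlsson and Oblomkov constructed a monomial basis of the diagonal coinvariant ring by means of affine Springer fibers~\cite{carlsson18}, and Jiang deduced from it a basis of determinants for $M_{1}$~\cite{jiang25}. Jiang also proposed a candidate for $m>1$ which is adapted to the bounce statistic; we do not treat that candidate here. Cavey determined the leading monomials of the space spanned by products of $m$ alternating polynomials~\cite{cavey22}. To our knowledge, no explicit basis of $M_{m}$ for general $n$ has been established for any $m>1$.

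The splitting of the columns modulo $m$ is already present in the conjecture in \cite{lee13}. From \cite{kallipoliti15} we take its description by height sequences, and the observation that the strip decompositions are precisely the tuples of paths whose interleaved heights increase weakly. This is what singles out the leading terms in Theorem~\ref{thm:triangular}. The idea of studying a graded quotient through a filtered deformation appears in work of Garsia and Procesi~\cite{garsia92}, and for diagonal coinvariants in work of Gordon~\cite{gordon03}. A triangularity argument in a deformation is also central in \cite{carlsson18}. Apart from classical results, our proof uses Haiman's dimension formula, a reducedness theorem of Gan and Ginzburg~\cite{gan06}, and a bijection of Loehr~\cite{loehr05}. We state each of them where it is needed.

\smallskip

Section~\ref{sec:strips} contains the combinatorial part. We recall the strip decomposition in Section~\ref{sec:paths}, study the two statistics in Section~\ref{sec:statistics}, and prove Theorem~\ref{thm:triangular} in Section~\ref{sec:triangular}. Section~\ref{sec:application} contains the algebraic part. After some preparation in Sections~\ref{sec:ideal} and \ref{sec:semi}, we prove Theorem~\ref{thm:degeneration} in Section~\ref{sec:proof_degeneration} and Theorem~\ref{thm:basis} in Section~\ref{sec:proof_basis}.

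\section{The Strip Determinants}
  \label{sec:strips}
In this section we define the polynomials $P_{\pf}$ and prove Theorem~\ref{thm:triangular}. Throughout, $m$ and $n$ are positive integers. We write $[n]=\{1,2,\ldots,n\}$, and for $k\in[mn]$ we abbreviate $\bar{k}=\lceil k/m\rceil$.

\subsection{The $m$-Dyck Paths and Their Strips}
  \label{sec:paths}
The set $\Dm$ consists of the paths from $(0,0)$ to $(mn,n)$ with unit north- and east-steps that never go below the line $x=my$. Its cardinality is the Fu{\ss}--Catalan number
\[
	\Cat^{(m)}(n)=\frac{1}{mn+1}\binom{(m+1)n}{n}.
\]
If the $k$-th east-step of $\pf\in\Dm$ ends in $(k,h_{k})$, then we call $(h_{1},\ldots,h_{mn})$ the \emph{height sequence} of $\pf$. The height sequences are precisely the weakly increasing integer sequences with $\bar{k}\leq h_{k}\leq n$ for all $k$. We put $h_{mn+1}=n$. For $k\in[mn]$, the point $(k,y)$ then lies on $\pf$ if and only if $h_{k}\leq y\leq h_{k+1}$.

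\begin{definition}[\cite{kallipoliti15}]\label{def:strip}
	The \emph{strip decomposition} of $\pf\in\Dm$ is the tuple $(\qf_{1},\ldots,\qf_{m})$, where $\qf_{j}\in D_{n}^{(1)}$ has height sequence $(h_{j},h_{j+m},\ldots,h_{j+(n-1)m})$.
\end{definition}

The monomial $v^{\pf}=v_{h_{1}}\cdots v_{h_{mn}}$ determines $\pf$, so these monomials form a basis of $V_{m}$. Moreover, we have $v^{\pf}=v^{\qf_{1}}v^{\qf_{2}}\cdots v^{\qf_{m}}$.

An arbitrary $m$-tuple of Dyck paths can be interleaved to a sequence $g=(g_{1},\ldots,g_{mn})$, and it is a strip decomposition if and only if $g$ increases weakly. The next lemma compares other sequences with their sorted versions. We define the \emph{weight} of an integer sequence $g$ by
\[
	\omega(g)=\sum_{k=1}^{mn}(mg_{k}-k)^{2}.
\]

\begin{lemma}\label{lem:sorting}
	Let $g$ be an integer sequence with $\bar{k}\leq g_{k}\leq n$ for all $k\in[mn]$, and let $h'$ be its weakly increasing rearrangement. Then $h'$ is the height sequence of a path in $\Dm$. Moreover, $\omega(h')\leq\omega(g)$, with equality only if $g=h'$.
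\end{lemma}
\begin{proof}
	The entries $g_{k},g_{k+1},\ldots,g_{mn}$ are all at least $\bar{k}$. Hence at least $mn-k+1$ entries of $h'$ are at least $\bar{k}$, which implies $h'_{k}\geq\bar{k}$. If $k<l$ and $g_{k}>g_{l}$, then exchanging these two entries decreases the weight by $2m(l-k)(g_{k}-g_{l})>0$. Since $h'$ arises from $g$ by a sequence of such exchanges, the second claim follows.
\end{proof}

Lemma~\ref{lem:sorting} shows that a product of $m$ monomials from $V_{1}$ lies in $V_{m}$, and the strip decomposition shows that these products span $V_{m}$. Thus $\bigoplus_{m\geq 0}V_{m}$ is the subalgebra of $\CC[v_{1},\ldots,v_{n}]$ generated by $V_{1}$.

\subsection{Two Statistics}
  \label{sec:statistics}
The \emph{level} of a point $(x,y)$ is $my-x$. A north-step raises the level by $m$, and an east-step lowers it by $1$.

\begin{definition}\label{def:statistics}
	Let $\pf\in\Dm$ and $k\in[mn]$. We put $a_{k}=h_{k}-\bar{k}$ and $b_{k}=\lvert B_{k}\rvert$, where
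	\[
		B_{k}=\bigl\{l\in[mn]\mid l>k,\;l\equiv k\;(\mathrm{mod}\;m),\;\text{and}\;h_{l}\leq\bar{l}+a_{k}\leq h_{l+1}\bigr\}.
	\]
	Further, we put $\area(\pf)=\sum_{k}a_{k}$ and $\dinv(\pf)=\sum_{k}b_{k}$.
\end{definition}

The lattice points of $\pf$ that come after $(k,h_{k})$ and have the same level are precisely the points $(l,\bar{l}+a_{k})$ with $l\in B_{k}$. So this agrees with the description in the introduction.

In \cite{lee13} the number $b_{k}$ is defined by arms and legs. The next lemma shows that the two definitions agree; it is not needed for the proofs. A square $w$ of the $mn\times n$ rectangle above $\pf$ determines an east-step (in its column) and a later north-step (in its row). Let $\arm(w)$ and $\leg(w)$ be the numbers of east-steps and of north-steps, respectively, strictly between these two steps.

\begin{lemma}\label{lem:arm_leg}
	The number $b_{k}$ counts the squares $w$ above $\pf$ in column $k$ that satisfy
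	\[
		m\leg(w)\leq\arm(w)\leq m\bigl(\leg(w)+1\bigr).
	\]
\end{lemma}
\begin{proof}
	Let $d$ be the level of $(k,h_{k})$. The north-step of $w$ starts at level $\alpha=d+m\leg(w)-\arm(w)$, so the condition reads $\alpha\leq d\leq\alpha+m$. Call such a north-step relevant. After a relevant step, the path stays above level $d$ until it next visits level $d$, and such a visit does occur. Conversely, the path cannot return to level $d$ without a relevant step. Hence there is exactly one relevant step between any two consecutive visits to level $d$, and there is none after the last visit.
\end{proof}

Now let $\alpha_{i}$ be the level at which the $i$-th north-step of $\pf$ starts. Haiman's statistic is
\[
	H(\pf)=\sum_{i<j}\mathrm{sc}(\alpha_{i}-\alpha_{j}),\qquad\text{where}\quad
	\mathrm{sc}(p)=\begin{cases}m+1-p, & \text{if}\;1\leq p\leq m,\\ m+p, & \text{if}\;-m\leq p\leq 0,\\ 0, & \text{otherwise}.\end{cases}
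\]

\begin{theorem}[\cite{loehr05}]\label{thm:loehr}
	There is a bijection $\varphi:\Dm\to\Dm$ with $\area\bigl(\varphi(\pf)\bigr)=H(\pf)$ for all $\pf$.
\end{theorem}

\begin{lemma}\label{lem:moment}
	We have $\dinv(\pf)=H(\pf)$ for all $\pf\in\Dm$. Consequently,
	\[
		\sum_{\pf\in\Dm}\dinv(\pf)=\sum_{\pf\in\Dm}\area(\pf).
	\]
\end{lemma}
\begin{proof}
	By definition, $\dinv(\pf)$ counts the pairs $(e,e')$, where $e$ is an east-step and $e'$ is a later step that ends at the same level $d$. Consider an initial part of $\pf$ that ends at level at most $d$. It crosses level $d+\tfrac{1}{2}$ equally often in both directions. So the number of its east-steps that end at level $d$ equals the number of its north-steps $i$ with $\alpha_{i}\leq d<\alpha_{i}+m$. We distinguish two cases.

	(i) Let $e'$ be an east-step. We apply the observation to the whole path. The intervals $[\alpha_{i},\alpha_{i}+m)$ and $[\alpha_{j},\alpha_{j}+m)$ share $\max\{0,m-\lvert\alpha_{i}-\alpha_{j}\rvert\}$ integers, so the number of these pairs is $\sum_{i<j}\max\{0,m-\lvert\alpha_{i}-\alpha_{j}\rvert\}$.

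	(ii) Let $e'$ be the $j$-th north-step, so that $d=\alpha_{j}+m$. We apply the observation to the part of $\pf$ before $e'$. The number of choices for $e$ is the number of $i<j$ with $1\leq\alpha_{i}-\alpha_{j}\leq m$.

	The two contributions add up to $H(\pf)$. The last claim follows from Theorem~\ref{thm:loehr}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:triangular}}
  \label{sec:triangular}
From now on we put $v_{i}=0$ for $i>n$.

\begin{definition}\label{def:deformed}
	Let $\pf\in\Dm$. For $k\in[mn]$ let $f_{k}(z)=\prod_{l\in B_{k}}(z-\bar{l})$, which is a monic polynomial of degree $b_{k}$. We define
	\[
		P_{\pf}=\prod_{j=1}^{m}\det\Bigl(f_{k}(i)\,v_{i+a_{k}}\Bigr)_{i\in[n],\;k\in\{j,j+m,\ldots,j+(n-1)m\}}.
	\]
\end{definition}

Let $\qf,\pf\in\Dm$ be distinct, with height sequences $h'$ and $h$. We write $\qf\prec\pf$ if either $\omega(h')<\omega(h)$, or $\omega(h')=\omega(h)$ and $h'_{k}<h_{k}$ for the largest index $k$ with $h'_{k}\neq h_{k}$. This is a total order.

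\begin{proof}[Proof of Theorem~\ref{thm:triangular}]
	In the $j$-th determinant, we label row $i$ by the unique $k\equiv j\pmod{m}$ with $\bar{k}=i$. Expanding all $m$ determinants gives
	\begin{equation}\label{eq:expansion}
		P_{\pf}=\sum_{\pi}\pm\prod_{k=1}^{mn}f_{\pi(k)}(\bar{k})\,v_{\bar{k}+a_{\pi(k)}},
	\end{equation}
	where $\pi$ runs over the permutations of $[mn]$ that preserve residues modulo $m$.

	The identity contributes $v^{\pf}$ with coefficient $\prod_{k}f_{k}(\bar{k})$. This is not zero, because $\bar{l}>\bar{k}$ for every $l\in B_{k}$.

	Now suppose that $\pi$ is not the identity, and that its term in \eqref{eq:expansion} is not zero. Put $g_{k}=\bar{k}+a_{\pi(k)}$. Then $\bar{k}\leq g_{k}\leq n$. By Lemma~\ref{lem:sorting}, the term is a multiple of $v^{\qf}$, where the height sequence $h'$ of $\qf\in\Dm$ is the weakly increasing rearrangement of $g$. It suffices to show that $\qf\prec\pf$.

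	The number $m\bar{k}-k$ depends only on the residue of $k$. Therefore
	\[
		mg_{k}-k=(m\bar{k}-k)+ma_{\pi(k)}=mh_{\pi(k)}-\pi(k),
	\]
	and it follows that $\omega(g)=\omega(h)$. We distinguish two cases.

	(i) Suppose that $g$ is not weakly increasing. Lemma~\ref{lem:sorting} gives $\omega(h')<\omega(g)=\omega(h)$, and hence $\qf\prec\pf$.

	(ii) Suppose that $g$ is weakly increasing, which means that the terms chosen from the $m$ determinants form the strip decomposition of $\qf$. Then $h'=g$ and $\omega(h')=\omega(h)$. Let $k$ be the largest index with $\pi(k)\neq k$. We have $\pi(k)<k$, and $g_{l}=h_{l}$ for all $l>k$. If $k<mn$, then $g_{k}\leq g_{k+1}=h_{k+1}$, and if $k=mn$, then $g_{k}\leq n=h_{k+1}$. Assume that $g_{k}\geq h_{k}$. Then
	\[
		h_{k}\leq\bar{k}+a_{\pi(k)}\leq h_{k+1},
	\]
	so that $k\in B_{\pi(k)}$ and $f_{\pi(k)}(\bar{k})=0$. This contradicts the choice of $\pi$. Thus $g_{k}<h_{k}$, and again $\qf\prec\pf$.
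\end{proof}

\begin{example}\label{ex:square}
	Let $m=2$ and $n=3$, and let $\pf$ have height sequence $(1,1,3,3,3,3)$. Both strips have height sequence $(1,3,3)$. We find $(a_{k})=(0,0,1,1,0,0)$, as well as $B_{1}=\{5\}$, $B_{2}=\{6\}$, and $B_{k}=\emptyset$ for $k>2$. Hence
	\[
		\Delta_{\pf}=\begin{vmatrix}x_{1}&y_{1}&1\\x_{2}&y_{2}&1\\x_{3}&y_{3}&1\end{vmatrix}^{2}
		\quad\text{and}\quad
		P_{\pf}=\begin{vmatrix}-2v_{1}&v_{2}&v_{1}\\-v_{2}&v_{3}&v_{2}\\0&0&v_{3}\end{vmatrix}^{2}
		=4v_{1}^{2}v_{3}^{4}-4v_{1}v_{2}^{2}v_{3}^{3}+v_{2}^{4}v_{3}^{2}.
	\]
	The first monomial is $v^{\pf}$, and its height sequence has weight $15$. The second belongs to $(1,2,2,3,3,3)$, which has weight $11$, as in case (i). The third belongs to $(2,2,2,2,3,3)$, which has weight $15$ but a smaller fourth entry, as in case (ii).
\end{example}

\section{Application: The Powers of the Diagonal Ideal}
  \label{sec:application}
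In this section we transfer Theorem~\ref{thm:triangular} to the space $M_{m}$. We lift products of alternating polynomials to functions of two matrices and a vector, and then we evaluate these functions at two matrices that do not commute.

\subsection{The Diagonal Ideal}
  \label{sec:ideal}
The space $A\subseteq R$ of alternating polynomials is spanned by the determinants $\det\bigl(x_{i}^{r_{j}}y_{i}^{s_{j}}\bigr)_{i,j\in[n]}$. Let $A^{m}$ be the span of all products of $m$ elements of $A$. It is a module over the invariant ring $R^{\mathfrak{S}_{n}}$. Let $\nf=\mf\cap R^{\mathfrak{S}_{n}}$. By a theorem of Weyl~\cite{weyl46}, this ideal of $R^{\mathfrak{S}_{n}}$ is generated by the polarized power sums $p_{a,b}=\sum_{i}x_{i}^{a}y_{i}^{b}$ with $a+b>0$.

\begin{lemma}\label{lem:alternants}
	The inclusion $A^{m}\subseteq I^{m}$ induces an isomorphism $A^{m}/\nf A^{m}\cong M_{m}$.
\end{lemma}
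\begin{proof}
	Since $I^{m}=RA^{m}$, the map is surjective. Suppose that $F\in A^{m}$ can be written as $\sum_{i}G_{i}F_{i}$ with $G_{i}\in\mf$ and $F_{i}\in A^{m}$. The polynomials $F$ and $F_{i}$ all transform by the $m$-th power of the sign character. Averaging over $\mathfrak{S}_{n}$, we may therefore replace each $G_{i}$ by its symmetrization, which lies in $\nf$.
\end{proof}

We write $M_{m}^{r,s}$ for the component of degree $r$ in $x$ and degree $s$ in $y$. Exchanging $x$ and $y$ preserves $I$ and $\mf$, so that
\begin{equation}\label{eq:symmetry}
	\dim M_{m}^{r,s}=\dim M_{m}^{s,r}.
\end{equation}
Haiman identified the Hilbert series of $M_{m}$ with a rational expression studied by Garsia and Haiman. We need only its value at $q=t=1$.

\begin{theorem}[\cite{haiman02}, together with \cite{garsia96}]\label{thm:haiman}
	For all $m,n>0$ we have $\dim M_{m}=\Cat^{(m)}(n)$.
\end{theorem}

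\subsection{Semi-Invariants of Two Matrices and a Vector}
  \label{sec:semi}
Let $\Sc$ be the ring of polynomial functions of two complex $n\times n$ matrices $X,Y$ and a column vector $v\in\CC^{n}$. Let $\Sc_{m}$ be the space of all $\Phi\in\Sc$ with
\[
	\Phi(gXg^{-1},gYg^{-1},gv)=\det(g)^{m}\,\Phi(X,Y,v)\qquad\text{for all}\;g\in GL_{n}(\CC).
\]
It is the direct sum of its components $\Sc_{m}^{r,s}$ of degree $r$ in $X$ and degree $s$ in $Y$. A \emph{word} is a product of copies of $X$ and $Y$, possibly empty. The following statement is a form of the first fundamental theorem of invariant theory, see \cite{weyl46,procesi76} and the appendix of \cite{gan06}.

\begin{theorem}\label{thm:fft}
	The space $\Sc_{m}$ is spanned by the products of any number of traces of words with exactly $m$ determinants of the form $\det(W_{1}v,W_{2}v,\ldots,W_{n}v)$, where $W_{1},\ldots,W_{n}$ are words.
\end{theorem}

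We define a ring homomorphism $\res:\Sc\to R$ by
\[
	\res\Phi=\Phi\bigl(\diag(x_{1},\ldots,x_{n}),\diag(y_{1},\ldots,y_{n}),(1,\ldots,1)^{T}\bigr).
\]
It sends the trace of a nonempty word to a polarized power sum, and it sends $\det\bigl(X^{r_{j}}Y^{s_{j}}v\bigr)_{j\in[n]}$ to $\det\bigl(x_{i}^{r_{j}}y_{i}^{s_{j}}\bigr)$. By Theorem~\ref{thm:fft}, it maps $\Sc_{m}^{r,s}$ onto the component of $A^{m}$ of bidegree $(r,s)$.

To describe the kernel, we adjoin a row vector $w$ of $n$ further variables, and we write $[X,Y]=XY-YX$.

\begin{theorem}[{\cite[Section~1.1]{gan06}}]\label{thm:reduced}
	The entries of the matrix $[X,Y]+vw$ generate a radical ideal in the ring of polynomial functions of $X,Y,v,w$.
\end{theorem}

The vector $v$ is \emph{cyclic} for $(X,Y)$ if the vectors $Wv$ span $\CC^{n}$, where $W$ runs over all words. We use two standard facts.

\begin{theorem}[{\cite[Chapters~1 and 2]{nakajima99}, \cite{fogarty68}}]\label{thm:hilbert}
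	\leavevmode
	\begin{enumerate}
		\item[(i)] If $[X,Y]+vw=0$ and $v$ is cyclic, then $w=0$.
		\item[(ii)] In the variety of triples $(X,Y,v)$ with $[X,Y]=0$ and $v$ cyclic, the triples that are conjugate to two diagonal matrices and the vector $(1,\ldots,1)^{T}$ are dense.
	\end{enumerate}
\end{theorem}

Part (ii) expresses that the reduced subschemes are dense in the Hilbert scheme of $n$ points in the plane. The next lemma is essentially contained in the appendix of \cite{gan06}. We include its derivation.

\begin{lemma}\label{lem:kernel}
	Let $m>0$, and let $\Phi\in\Sc_{m}^{r,s}$ be nonzero with $\res\Phi=0$. Then $r,s>0$, and there is a matrix $\Psi$ with entries in $\Sc$ such that
	\[
		\Phi=\tr\bigl(\Psi\,[X,Y]\bigr)\qquad\text{and}\qquad\tr(\Psi Y)\in\Sc_{m}^{r-1,s}.
	\]
\end{lemma}
\begin{proof}
	Consider a point $(X,Y,v,w)$ with $[X,Y]+vw=0$. If $v$ is not cyclic, then every determinant in Theorem~\ref{thm:fft} vanishes at this point, and so does $\Phi$, because $m>0$. If $v$ is cyclic, then $X$ and $Y$ commute by Theorem~\ref{thm:hilbert}(i). The semi-invariant $\Phi$ vanishes on the dense set of Theorem~\ref{thm:hilbert}(ii), and hence it vanishes at this point too.

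	By the Nullstellensatz and Theorem~\ref{thm:reduced}, the polynomial $\Phi$ lies in the ideal generated by the entries of $[X,Y]+vw$. Since $\Phi$ does not involve $w$, we may set $w=0$, and we obtain $\Phi=\tr(\Psi[X,Y])$ for some matrix $\Psi$ over $\Sc$. It follows that $r,s>0$. Passing to homogeneous components, we may assume that the entries of $\Psi$ have bidegree $(r-1,s-1)$.

	The linear map $\Psi\mapsto\tr(\Psi[X,Y])$ is equivariant for the reductive group $GL_{n}(\CC)$. Projecting to an isotypic component, we may thus assume in addition that
	\[
		\Psi(gXg^{-1},gYg^{-1},gv)=\det(g)^{m}\,g\,\Psi(X,Y,v)\,g^{-1}
	\]
	for all $g$. Then $\tr(\Psi Y)\in\Sc_{m}^{r-1,s}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:degeneration}}
  \label{sec:proof_degeneration}
Let $X_{0}=\diag(1,2,\ldots,n)$, and let $Y_{0}$ be the nilpotent matrix with $(Y_{0}v)_{i}=v_{i+1}$. Then
\begin{equation}\label{eq:commutator}
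	[X_{0},Y_{0}]=-Y_{0}.
\end{equation}
We define a ring homomorphism $\ev:\Sc\to\CC[v_{1},\ldots,v_{n}]$ by $\ev\Phi=\Phi(X_{0},Y_{0},v)$. Let $V_{m}^{s}$ be the span of the monomials $v^{\pf}$ with $\pf\in\Dm$ and $\area(\pf)=s$.

\begin{lemma}\label{lem:evaluation}
	We have $\ev\bigl(\Sc_{m}^{r,s}\bigr)\subseteq V_{m}^{s}$.
\end{lemma}
\begin{proof}
	Let $W$ be a word that contains the letter $Y$ exactly $a$ times. Then $\ev(\tr W)$ is a constant, which is zero if $a>0$. The $i$-th entry of $W(X_{0},Y_{0})v$ is a scalar multiple of $v_{i+a}$. Now expand one of the products in Theorem~\ref{thm:fft}, and label the rows of its $m$ determinants by $[mn]$ as in \eqref{eq:expansion}. Every nonzero term is a multiple of a monomial $\prod_{k}v_{g_{k}}$ with $\bar{k}\leq g_{k}\leq n$ and $\sum_{k}(g_{k}-\bar{k})=s$. The claim follows from Lemma~\ref{lem:sorting}.
\end{proof}

\begin{definition}\label{def:filtration}
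	For $m>0$ and $r\geq -1$ we put
	\[
		F_{r}V_{m}^{s}=\sum_{0\leq r'\leq r}\ev\bigl(\Sc_{m}^{r',s}\bigr)\qquad\text{and}\qquad F_{r}V_{m}=\bigoplus_{s\geq 0}F_{r}V_{m}^{s}.
	\]
	The space $V_{0}=\CC$ is placed in filtration degree zero.
\end{definition}

This filtration is multiplicative, since $\ev$ is a ring homomorphism. The next lemma shows that it is exhaustive, and it relates $P_{\pf}$ to $\Delta_{\pf}$.

\begin{lemma}\label{lem:lift}
	Let $\pf\in\Dm$, and put $r=\dinv(\pf)$ and $s=\area(\pf)$. There is some $\Phi_{\pf}\in\Sc_{m}^{r,s}$ with
	\[
		\res\Phi_{\pf}=\Delta_{\pf}\qquad\text{and}\qquad P_{\pf}-\ev\Phi_{\pf}\in F_{r-1}V_{m}^{s}.
	\]
	In particular, $P_{\pf}\in F_{r}V_{m}^{s}$, and $F_{r'}V_{m}=V_{m}$ for all sufficiently large $r'$.
\end{lemma}
\begin{proof}
	Let $k$ run through the $j$-th strip, and consider
	\[
		\Phi_{\pf}=\prod_{j=1}^{m}\det\bigl(X^{b_{k}}Y^{a_{k}}v\bigr)_{k}\qquad\text{and}\qquad
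		\Phi'_{\pf}=\prod_{j=1}^{m}\det\bigl(f_{k}(X)Y^{a_{k}}v\bigr)_{k}.
	\]
	Then $\res\Phi_{\pf}=\Delta_{\pf}$. The $i$-th entry of $f_{k}(X_{0})Y_{0}^{a_{k}}v$ is $f_{k}(i)v_{i+a_{k}}$, so that $\ev\Phi'_{\pf}=P_{\pf}$. Since $f_{k}$ is monic of degree $b_{k}$, multilinearity shows that $\Phi'_{\pf}-\Phi_{\pf}\in\sum_{r'<r}\Sc_{m}^{r',s}$. The last claim follows from Theorem~\ref{thm:triangular}.
\end{proof}

\begin{proposition}\label{prop:theta}
	Let $m>0$. For all $r,s\geq 0$ there is an isomorphism
	\[
		\theta:M_{m}^{r,s}\to F_{r}V_{m}^{s}/F_{r-1}V_{m}^{s}
	\]
	which sends the class of $\res\Phi$ to the class of $\ev\Phi$ for every $\Phi\in\Sc_{m}^{r,s}$.
\end{proposition}
\begin{proof}
	Suppose that $\Phi\in\Sc_{m}^{r,s}$ is nonzero and $\res\Phi=0$. Lemma~\ref{lem:kernel} and \eqref{eq:commutator} give
	\[
		\ev\Phi=\ev\tr\bigl(\Psi[X,Y]\bigr)=-\ev\tr(\Psi Y)\in F_{r-1}V_{m}^{s}.
	\]
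	Hence the stated rule defines a linear map on the component of $A^{m}$ of bidegree $(r,s)$. It is surjective by Definition~\ref{def:filtration}.

	The component of $\nf A^{m}$ of bidegree $(r,s)$ is spanned by the polynomials
	\[
		p_{a,b}\cdot\res\Phi=\res\bigl(\tr(X^{a}Y^{b})\,\Phi\bigr),\qquad\text{where}\;a+b>0\;\text{and}\;\Phi\in\Sc_{m}^{r-a,s-b}.
	\]
	If $b>0$, then $\ev\bigl(\tr(X^{a}Y^{b})\Phi\bigr)=0$. If $b=0$, then $a>0$, and $\ev\bigl(\tr(X^{a})\Phi\bigr)$ is a scalar multiple of $\ev\Phi\in F_{r-a}V_{m}^{s}\subseteq F_{r-1}V_{m}^{s}$. So our map vanishes on this component, and by Lemma~\ref{lem:alternants} it induces a surjection $\theta$ as stated.

	Finally, we sum over all $r$ and $s$. By Lemma~\ref{lem:lift}, the dimensions of the targets add up to $\dim V_{m}=\Cat^{(m)}(n)$. By Theorem~\ref{thm:haiman}, the same holds for the sources. Hence every $\theta$ is bijective.
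\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degeneration}]
	Together with the identity of $\CC$ in degree $m=0$, the maps of Proposition~\ref{prop:theta} form a linear isomorphism from $\bigoplus_{m\geq 0}I^{m}/\mf I^{m}$ to the associated graded ring of $\bigoplus_{m\geq 0}V_{m}$. It respects products, because $\res$ and $\ev$ do.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:basis}}
  \label{sec:proof_basis}
A basis of a filtered space need not give a basis of the associated graded space, since some linear combination of its elements might lie in a smaller part of the filtration than expected. The symmetry \eqref{eq:symmetry} rules this out for the polynomials $P_{\pf}$.

\begin{proposition}\label{prop:compatible}
	For every $r\geq 0$, the polynomials $P_{\pf}$ with $\dinv(\pf)\leq r$ form a basis of $F_{r}V_{m}$.
\end{proposition}
\begin{proof}
	These polynomials are linearly independent by Theorem~\ref{thm:triangular}, and they lie in $F_{r}V_{m}$ by Lemma~\ref{lem:lift}. Since $\dim V_{m}=\lvert\Dm\rvert$, we obtain
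	\begin{equation}\label{eq:codimension}
		\dim V_{m}-\dim F_{r}V_{m}\leq\bigl\lvert\{\pf\in\Dm\mid\dinv(\pf)>r\}\bigr\rvert.
	\end{equation}
	We have to show that equality holds, and we do so by summing over all $r\geq 0$. The right-hand sides add up to $\sum_{\pf}\dinv(\pf)$. For the left-hand sides we use, in this order, Proposition~\ref{prop:theta}, the symmetry \eqref{eq:symmetry}, and Proposition~\ref{prop:theta} again:
	\begin{align*}
		\sum_{r\geq 0}\bigl(\dim V_{m}-\dim F_{r}V_{m}\bigr) & =\sum_{r,s\geq 0}r\dim M_{m}^{r,s}
		=\sum_{r,s\geq 0}s\dim M_{m}^{r,s}\\
		& =\sum_{s\geq 0}s\dim V_{m}^{s}
		=\sum_{\pf\in\Dm}\area(\pf).
	\end{align*}
	By Lemma~\ref{lem:moment} the two sums agree. Thus \eqref{eq:codimension} is an equality for every $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:basis} and Corollary~\ref{cor:hilbert}]
	We have $P_{\pf}\in V_{m}^{\area(\pf)}$. Hence Proposition~\ref{prop:compatible} implies that the classes of the polynomials $P_{\pf}$ with $\dinv(\pf)=r$ and $\area(\pf)=s$ form a basis of $F_{r}V_{m}^{s}/F_{r-1}V_{m}^{s}$. By Lemma~\ref{lem:lift}, the isomorphism $\theta$ sends the class of $\Delta_{\pf}$ to the class of $P_{\pf}$. Therefore the classes of the corresponding polynomials $\Delta_{\pf}$ form a basis of $M_{m}^{r,s}$. This proves the corollary and the first statement of the theorem. The second statement is equivalent to the first by the graded version of Nakayama's lemma.
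\end{proof}

\begin{remark}\label{rem:expansion}
	The proof also tells us how to expand any product of $m$ determinants $\det\bigl(x_{i}^{r_{j}}y_{i}^{s_{j}}\bigr)$ in our basis of $M_{m}$. Suppose that the product has degree $r$ in $x$. We replace each factor by $\det\bigl(i^{r_{j}}v_{i+s_{j}}\bigr)$, and we write the result as $\sum_{\pf}\gamma_{\pf}P_{\pf}$ by solving the triangular system of Theorem~\ref{thm:triangular}. By Proposition~\ref{prop:compatible}, only paths with $\dinv(\pf)\leq r$ occur. By Proposition~\ref{prop:theta}, the original product is congruent modulo $\mf I^{m}$ to the sum of the terms $\gamma_{\pf}\Delta_{\pf}$ with $\dinv(\pf)=r$.
\end{remark}

\end{document}
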